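\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remarks}
\newtheorem{nota}[prop]{Notations}
\numberwithin{equation}{prop}

\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\U}{\mathfrak U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fa}{\mathfrak a}
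\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bO}{\mathbf O}
\newcommand{\hdag}{{}^{\dag}}
\newcommand{\RG}{\mathbb R\underline{\Gamma}^{\dag}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title{Stability of holonomicity with a Frobenius structure\\ only away from the divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\X$ be a smooth formal scheme over a complete discrete valuation ring of mixed
characteristic with perfect residue field, and let $T$ be any divisor of its special fibre.
We prove that a coherent $\D^\dag_\X(\hdag T)_\Q$-module, on which no Frobenius structure is
given, is overholonomic as soon as its restriction to the complement of $T$ is a holonomic
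$F$-module. The Frobenius structure then extends across $T$. This goes beyond the strongest
of Berthelot's conjectures on holonomicity, and we show that it fails for extensions of
$F$-modules. We also prove that projective direct images preserve holonomicity without any
Frobenius structure.
\end{abstract}

\tableofcontents

\section*{Introduction}

Berthelot's arithmetic $\D$-modules provide coefficients for $p$-adic cohomology
(see \cite{Be02}). Let $\V$ be a complete discrete valuation ring of mixed characteristic
$(0,p)$ with perfect residue field $k$. Let $\X$ be a smooth formal $\V$-scheme, $T$ a divisor
of its special fibre and $\U$ the complement of $T$. In \cite[5.3.6]{Be02}, Berthelot conjectured
that holonomic $F$-complexes are stable under the cohomological operations. His conjecture D
implies the others. It predicts that a coherent $F$-$\D^\dag_\X(\hdag T)_\Q$-module which is
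holonomic on $\U$ is a holonomic $F$-$\D^\dag_{\X,\Q}$-module. Caro introduced the stronger
notion of overholonomicity and proved its stability \cite{Ca09}, and Caro and Tsuzuki showed
that overconvergent $F$-isocrystals are overholonomic \cite{CT}. Caro then proved conjecture D,
with an overholonomic conclusion, when $\X$ is proper and $T$ is ample \cite[2.1.1]{Ca11}.
Some hypothesis such as a Frobenius structure is necessary, because of Berthelot's example
with a Liouville exponent at the end of \cite{Be96}. On curves, it can be replaced by
non-Liouville conditions at the singular points \cite{Ca-curves}.

Our main result is Theorem \ref{main}. It removes from Caro's theorem the properness of $\X$,
the ampleness of $T$ and, above all, the Frobenius structure along $T$:
\begin{quote}
\emph{Let $\E$ be a coherent $\D^\dag_\X(\hdag T)_\Q$-module. Suppose that, locally on $\U$,
the module $\E|\U$ is holonomic and admits a Frobenius structure. Then $\E$ is an overholonomic
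$\D^\dag_{\X,\Q}$-module. Restriction to $\U$ is fully faithful on such modules. In particular,
every Frobenius structure on $\E|\U$ extends uniquely to $\E$.}
\end{quote}
Thus nothing but coherence is assumed along $T$. Conjecture D is the special case in which the
Frobenius structure is given on $\E$ from the start.

The first chapter treats isocrystals. We prove that a Frobenius structure on the convergent
isocrystal underlying an overconvergent isocrystal is automatically overconvergent
(see \ref{local} and \ref{global}). The closest earlier results are Kedlaya's full faithfulness
theorem \cite{Ke04} and its extension by Caro and D'Addezio to $F$-able overholonomic modules
\cite{CD}. Both start from Frobenius structures which are already overconvergent. With no
Frobenius structure at all, full faithfulness fails \cite{Ab11}.

The proof is local. Kedlaya's monodromy theorem without Frobenius reduces it to a differential
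module satisfying the Robba condition. We give its Frobenius antecedents bases in which the
connection is logarithmic up to a doubly exponentially small error. The convergent Frobenius
structure places all these bases in a single module, where the operator $\psi$ compares them.
This comparison forces the eigenvalues of the residues towards a finite set of rational numbers,
and then bounds the polar parts of horizontal sections. The projectors we use come from the
theory of $p$-adic exponents of Christol, Mebkhout and Dwork (see \cite[Ch.~13]{Ke22}).
The iteration of $\psi$ on lattices is inspired by Colmez \cite{Co} and by Blickle and
B\"ockle \cite{BB}. The filtration in \ref{lattices} is akin to the PBQ filtration of
Chiarellotto and Tsuzuki \cite{ChT}.

The second chapter passes to $\D$-modules. As in \cite{Ca11}, we argue by induction on the
dimension of the support. We project the support finitely onto an affine space, and realise a
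localisation of $\E$ as a direct summand of an overholonomic module, in the spirit of the descent
arguments of \cite{Ca06a}. One consequence is that an irreducible coherent
$\D^\dag_{\X,\Q}$-module is a holonomic $F$-module as soon as it is one on some open set meeting
its support (see \ref{generic}).

It is natural to ask whether Frobenius structures on the irreducible constituents of $\E|\U$
would suffice. They do not, even for an extension of the trivial isocrystal by itself
(see \ref{counter}). Finally, we prove that direct images by projective morphisms preserve
holonomicity with no Frobenius structure anywhere (see \ref{direct}). For $F$-complexes on
projective formal schemes, this is part of \cite[2.1.6]{Ca11}. We do not settle whether
\ref{direct} holds for non-projective proper morphisms, nor whether a counterexample like
\ref{counter} exists on a proper formal scheme.

\bigskip

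{\bf Notations.}
We write $\pi$ for a uniformiser of $\V$ and $K$ for its fraction field. We fix a power $q$ of
$p$ and an automorphism $\sigma$ of $\V$ lifting the $q$-th power map.

$\bullet$ Formal schemes are smooth, separated and quasi-compact over $\V$. Their special fibres
are denoted by the corresponding roman letters. Divisors are taken reduced and may be empty.

$\bullet$ An object $\M$ \emph{admits a Frobenius structure} if $(F^*)^s\M\cong\M$ for some
$s\geq1$. We may therefore replace $(q,\sigma)$ by $(q^s,\sigma^s)$ when convenient.

$\bullet$ The functors $f_+$, $f^!$, $\RG_Z$, $(\hdag T)$ and $\DD$ are those of \cite{Be02} and
\cite{Ca09}.

$\bullet$ In the first chapter, assertions depending on an integer $m$ are meant for all large
$m$. The letters $C>1$ and $c\in\mathbb N$ denote constants independent of $m$, which may grow
from one occurrence to the next. Bases are row vectors, and matrices carry the supremum norm.

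\section{Overconvergence of Frobenius structures}

The goal of this chapter is Theorem \ref{global}. The first two sections construct the bases
used to prove its local form \ref{local}.

\subsection{Lattices adapted to the operator $\psi$}

\begin{nota}
Put $S=\V[[t]]$. Let $\bO$ be the $\pi$-adic completion of $S[1/t]$ and put $\bE=\bO[1/p]$.
For $f=\sum f_it^i\in\bE$ and $0<r\leq1$, put
\[
|f|_r=\sup_i|f_i|r^i,\qquad |f|=|f|_1,\qquad f^-=\sum_{i<0}f_it^i,\qquad f(0)=f_0 .
\]
If $f\neq0$, let $\ord f$ be the least $i$ with $|f_i|=|f|$. We have
\begin{equation}\label{cauchy}
|f_i|\leq|f|_r\,r^{-i},\qquad |f|\,r^{\ord f}\leq|f|_r .
\end{equation}
For $r<1$ in $|K^\times|^\Q$, the ring $\bE^r=\{f:|f|_r<\infty\}$ of bounded functions on the
annulus $r<|t|<1$ is a principal ideal domain. It is complete for $\max(|\cdot|,|\cdot|_r)$.
The union of the $\bE^r$ is the field $\bE^\dag$. We put $\theta=t\,d/dt$ and
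$\varphi(\sum f_it^i)=\sum\sigma(f_i)t^{qi}$.

Let $D$ be a differential module of rank $n\geq1$ over $\bE$ with a Frobenius structure. The
latter is a $\varphi$-semilinear map $\varphi:D\to D$ whose image spans $D$ and which satisfies
$\theta\varphi=q\varphi\theta$. Every $x\in D$ is uniquely of the form
$\sum_{0\leq i<q}t^i\varphi(x_i)$, and we put $\psi(x)=x_0$. This applies in particular to
$D=\bE$. Then
\[
x_i=\psi(t^{-i}x),\quad \psi(\varphi(f)x)=f\psi(x),\quad \psi(f\varphi(x))=\psi(f)x,\quad
\psi\theta=q\theta\psi .
\]
Fix $\nu\geq1$ such that $\vartheta=p^\nu\theta$ preserves some $\bO$-lattice of $D$. If
$M\subset D$ is a submodule over $S$ or over $\bO$, so are $\psi M$ and
$\langle M\rangle=\sum_{j\geq0}\vartheta^jM$. We have
$\langle\psi\langle M\rangle\rangle=\langle\psi M\rangle$.
\end{nota}

\begin{lemm}\label{lattices}
After replacing $\varphi$ by a power, there are a basis $d=(d_1,\dots,d_n)$ of $D$ and integers
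$a_1,\dots,a_n$ with the following properties. Let $L_m$ be the $\bO$-lattice with basis
$(p^{ma_i}d_i)_i$, and use this basis to identify $L_m/\pi L_m$ with $k((t))^n$. Then, for large $m$,
\[
\vartheta L_m\subset L_m,\qquad \langle\psi L_m\rangle=L_{m+1},
\]
and the maps $\bar\vartheta,\bar\psi:k((t))^n\to k((t))^n$ induced by $\vartheta$ and $\psi$ do
not depend on $m$.
\end{lemm}

\begin{proof}
Normalise slopes so that $p$ has slope $1$. We may assume that the slopes of $D$ are integers.
Let $s$ be the largest one. For the norm attached to a basis, the norm of $\psi^m$ is that of the
inverse of the matrix of $\varphi^m$. By the Dieudonn\'e--Manin classification, it is $|p|^{-ms}$
up to a bounded factor. Thus the powers of $\psi'=p^s\psi$ are bounded and do not tend to $0$.

If $L^0$ is any lattice, then $L=\sum_m\langle\psi'^mL^0\rangle$ is a lattice stable under
$\vartheta$ and $\psi'$. The lattices $\langle\psi'^mL\rangle$ decrease. Let $L'$ be their
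intersection. By Chevalley's lemma, for each $j$ we have
$\langle\psi'^mL\rangle\subset L'+\pi^jL$ for large $m$. Hence $L'\neq0$ and
$\langle\psi'L'\rangle=L'$. The subspace $D'=L'[1/p]$ is stable under $\theta$ and $\psi$.
Stability under $\psi$ gives $D'\subset\bE\,\varphi(D')$, and equality follows by comparing
dimensions. So $D'$ is stable under $\varphi$. The powers of $\psi'$ tend to $0$ on $D/D'$, whose
slopes are therefore less than $s$.

By induction, $D$ has a filtration stable under $\theta$ and $\varphi$, each graded piece of which
has a lattice $L'$ with $\langle\psi L'\rangle=p^aL'$. The integer $a$ increases strictly from one
piece to the next. Let $d$ lift bases of these lattices, and let $a_i$ be the integer attached to
$d_i$. In the bases $(p^{ma_i}d_i)_i$, the maps $\vartheta$ and $\psi$ are block triangular. Their
diagonal blocks are integral and independent of $m$. Every other nonzero block carries a factor
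$p^{m(a_j-a_i)}$ with $a_j>a_i$, so it vanishes modulo $\pi$ for large $m$. The equality
$\langle\psi L_m\rangle=L_{m+1}$ now follows from Nakayama's lemma.
\end{proof}

\begin{lemm}\label{lower}
Let $m_0$ be large and let $b$ be a basis of $L_{m_0}$. Write $Sb$ for its $S$-span and put
$\Lambda_m=\langle\psi^{m-m_0}(Sb)\rangle\subset L_m$. Then the image $\bar\Lambda_m$ of
$\Lambda_m$ in $k((t))^n$ contains $t^ck[[t]]^n$, with $c$ independent of $m$.
\end{lemm}

\begin{proof}
For a $k[[t]]$-submodule $M$ of $k((t))^n$, put $\Theta(M)=\sum_j\bar\vartheta^j\bar\psi M$. Then
$\bar\Lambda_{m+1}=\Theta(\bar\Lambda_m)$. Since $\nu\geq1$, the map $\bar\vartheta$ is
$k((t))$-linear, so $\Theta(t^{qi}M)=t^i\Theta(M)$. By \ref{lattices}, $\Theta(k[[t]]^n)$ spans
$k((t))^n$, so it contains some $t^{c'}k[[t]]^n$. If $\bar\Lambda_m$ contains $t^ik[[t]]^n$, then
$\bar\Lambda_{m+1}$ contains $t^{\lceil i/q\rceil+c'}k[[t]]^n$. These exponents remain bounded.
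\end{proof}

\subsection{Almost logarithmic bases of the Frobenius antecedents}

\begin{vide}\label{setting}
In this section $D=\bE\otimes N$, where $N$ is a differential module over $\bE^\dag$ satisfying
the Robba condition: its generic radius of convergence at radius $r$ equals $r$ for all $r$ close
to $1$. We do not assume that $\varphi$ preserves $N$. We keep the lattices $L_m$ of \ref{lattices}.

Fix a basis $e$ of $N$, and define $|x|_r$ for $x\in D$ through its coordinates in $e$. Fix $\rho$
close to $1$, of the form $|\pi|^{1/q^j}$, and put $r_m=\rho^{q^m}$. By the Dwork--Robba bound
(\cite{DR}, \cite[Ch.~18]{Ke22}), the operator $\binom\theta j=t^j(d/dt)^j/j!$ has norm
$O(j^{n-1})$ for both $|\cdot|$ and $|\cdot|_\rho$.
\end{vide}

\begin{lemm}\label{projector}
We have $\varphi^m\psi^m=\sum_{j\geq0}\gamma_{m,j}\binom\theta j$ on $D$, where
$\gamma_{m,j}=q^{-m}\sum_{\zeta^{q^m}=1}(\zeta-1)^j$. Consequently
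$|\varphi^m\psi^mx|_\rho\leq C^m|x|_\rho$.
\end{lemm}

\begin{proof}
On $t^i\varphi^m(D)$, the operator $\theta$ corresponds to $i+q^m\theta$ on $D$. Both sides of the
identity
\[
\sum_jX^j\binom{i+q^m\theta}{j}=(1+X)^i\sum_j\bigl((1+X)^{q^m}-1\bigr)^j\binom\theta j
\]
converge for $|X|<1$, and their value at $X=\zeta-1$ is $\zeta^i$. Averaging over $\zeta$ gives
the formula. The estimate follows from $|\gamma_{m,j}|\leq|q|^{-m}|p|^{j/q^m}$ and from
\ref{setting}.
\end{proof}

\begin{vide}
Put $\|x\|_m=|\varphi^mx|_\rho$ and $N_m=\{x\in D:\|x\|_m<\infty\}$. This is a module over
$\bE^{r_m}$, and $\|fx\|_m=|f|_{r_m}\|x\|_m$. By \ref{projector},
$\bE^\rho e=\bigoplus_{0\leq i<q^m}t^i\varphi^m(N_m)$. Hence $N_m$ is free of rank $n$, and
$\varphi^m$ sends a basis of $N_m$ to a basis of $N$. In particular, a basis of $N_m$ is a basis
of $D$. For $l\leq m$, we have
\begin{equation}\label{inner}
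\|\theta x\|_m\leq C^m\|x\|_m,\qquad \|\psi^{m-l}x\|_m\leq C^m\|x\|_l .
\end{equation}
Indeed, $\varphi^m\theta=q^{-m}\theta\varphi^m$ and $\varphi^m\psi^{m-l}=\varphi^m\psi^m\varphi^l$.
\end{vide}

\begin{lemm}\label{basis}
There is a basis $b_m=(b_{m,1},\dots,b_{m,n})$ of $N_m$ which is also a basis of $L_m$, and there
are real numbers $w_i$, depending on $m$, with $|w_i|\leq1$ and $|w_i-w_j|\leq1-1/n$, such that
$\|\sum f_ib_{m,i}\|_m$ and $\max_i|f_i|_{r_m}r_m^{w_i}$ always agree up to a factor between
$|\pi|$ and $|\pi|^{-1}$.
\end{lemm}

\begin{proof}
Write $r_m=|\pi|^a$ with $a$ a positive integer. The ring $R=\V[[x,y]]/(xy-\pi)$ is regular local
of dimension $2$. It is graded by $\Z/a$, with $\deg x=1$ and $\deg y=-1$. Putting $t=x^a$, we have
$R[1/\pi]=\bigoplus_{0\leq i<a}x^i\bE^{r_m}$. The primes of height one containing $\pi$ are $(y)$
and $(x)$. They correspond to the Gauss norms with $|x|=1$ and $|x|=|\pi|$, which extend $|\cdot|$
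and $|\cdot|_{r_m}$.

Extend accordingly the norm defined by $L_m$ and the norm $\|\cdot\|_m$ to $\bigoplus_ix^iN_m$,
declaring the summands orthogonal. Over the fraction field of $R$, their unit balls are lattices
over $R_{(y)}$ and $R_{(x)}$. The intersection of these two lattices with $\bigoplus_ix^iN_m$ is a
finite reflexive $R$-module having them as localisations. It is free, since $R$ is regular local
of dimension $2$. It is graded, so by Nakayama's lemma it has a homogeneous basis
$(x^{j_i}b_{m,i})_i$ with $b_{m,i}\in N_m$.

This gives the assertion with $w_i=-j_i/a$, apart from the inequalities on the $w_i$. Multiplying
$b_{m,i}$ by a power of $t$ changes $w_i$ by an integer. The inequalities can thus be arranged,
because any $n$ points of $\mathbb R/\Z$ lie on an arc of length $1-1/n$.
\end{proof}

\begin{nota}
Define matrices $G_m$, $\Psi_m$ and an element $\Delta_m\in\bE^\times$ by
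\[
\theta b_m=b_mG_m,\qquad b_m=\varphi(b_{m+1})\Psi_m,\qquad \det b_m=\Delta_m\det d .
\]
Then
\begin{equation}\label{gauge}
\Psi_mG_m=\theta\Psi_m+q\varphi(G_{m+1})\Psi_m .
\end{equation}
Fix a large $m_0$ and let $\Lambda_m$ be as in \ref{lower}, with $b=b_{m_0}$. Fix $\eta$ with
$\rho^{1/n}<\eta<1$. Let $\fa_m\subset\V$ be the ideal of elements of norm at most $\eta^{q^m}$.
\end{nota}

\begin{prop}\label{tower}
The following hold for large $m$.
\begin{enumerate}
\item The matrices $p^\nu G_m$ and $\Psi_m$ have entries in $\bO$, and
\[
|G_m^-|\leq\eta^{q^m},\qquad |(t^c\Psi_m)^-|\leq\eta^{q^m},\qquad |\Psi_m|_{r_m}\leq C^{q^m}.
\]
\item The integers $\ord\Delta_m$ are bounded.
\item $p^ct^cSb_m\subset\Lambda_m+\fa_mL_m\subset t^{-1}Sb_m+\fa_mL_m$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it 1) Upper bounds.}
We have $\psi(t^{-i}b_m)=b_{m+1}\psi(t^{-i}\Psi_m)$ and
$\Psi_m=\sum_{0\leq i<q}t^i\varphi\psi(t^{-i}\Psi_m)$. The integrality assertions thus follow from
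\ref{lattices}. By \eqref{inner} and \ref{basis},
\[
|G_m|_{r_m}\leq C^mr_m^{-1+1/n},\qquad
|\psi(t^{-i}\Psi_m)|_{r_{m+1}}\leq C^mr_{m+1}^{-2}\quad(0\leq i<q).
\]
Hence $|\Psi_m|_{r_m}\leq C^mr_m^{-2q}$. Likewise, the coordinates in $b_m$ of an element of
$\psi^{m-m_0}(Sb_{m_0})$ lie in $\bO$ and have $r_m$-norm at most $C^mr_m^{-1}$. Now apply
\eqref{cauchy}, noting that $C^mr_m^{1/n}\leq\eta^{q^m}$. This proves the first assertion. It also
shows that $\psi^{m-m_0}(Sb_{m_0})$ lies in
\[
M_m=t^{-1}Sb_m+\fa_mL_m .
\]
By the first assertion, $M_m$ is stable under $\vartheta$. So $\Lambda_m\subset M_m$.

{\it 2) The determinant.}
Write $\varphi^m(b_m)=eA_m$ and $\varphi(\det d)=u\det d$. Up to a fixed factor,
$\det A_m=\varphi^m(\Delta_m)\,u\,\varphi(u)\cdots\varphi^{m-1}(u)$. Since
$|\Delta_m|=|p|^{m\sum a_i}$, we obtain
\[
|\det A_m|\geq C^{-m},\qquad \ord\det A_m=q^m\ord\Delta_m+O(q^m).
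\]
On the other hand, $|\det A_m|_\rho\leq C\rho^{-nq^m}$ by \ref{basis}. By \eqref{cauchy},
$\ord\Delta_m$ is bounded below.

The image $\bar M_m$ of $M_m$ in $k((t))^n$ is a $k[[t]]$-lattice whose determinant has order
$\ord\Delta_m-n$. By \ref{lower}, $\bar M_m\supset\bar\Lambda_m\supset t^ck[[t]]^n$. Hence
$\ord\Delta_m$ is also bounded above, and $\dim_k\bar M_m/\bar\Lambda_m\leq l$ for some $l$
independent of $m$.

{\it 3) The lower bound.}
The module $W_m=M_m/(\Lambda_m+\fa_mL_m)$ is killed by a power of $\pi$, and
$W_m/\pi W_m=\bar M_m/\bar\Lambda_m$. So it is generated by $l$ elements over $\V$. By
Cayley--Hamilton, it is killed by a monic polynomial $g\in\V[t]$ of degree $l$. Since $\vartheta$
acts on $W_m$, the annihilator of $W_m$ is stable under $\vartheta$. It therefore contains
\[
\prod_{0\leq j<l}(\vartheta-p^\nu j)\,g=p^{\nu l}\,l!\,t^l .\qedhere
\]
\end{proof}

\begin{prop}\label{residues}
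There is a finite set $\Sigma\subset\Q$ such that the $p$-adic distance from the eigenvalues of
$G_m(0)$ to $\Sigma$ tends to $0$.
\end{prop}

\begin{proof}
{\it 1) Comparison of two consecutive bases.}
Put $a=\max|a_i|$, so that $p^aL_{m+1}\subset L_m$. Write $b_{m+1}=b_mB_m$. The matrices $B_m$ are
bounded. Fix $j\geq0$. The finite $S$-module $p^a\psi(Sb_{m_0})$ lies in $L_{m_0}$. For large $m$
it therefore lies in $t^{-q^{m-m_0}}Sb_{m_0}+\pi^jL_{m_0}$. Applying $\psi^{m-m_0}$ and then the
powers of $\vartheta$, we obtain from \ref{tower}, for large $m$,
\[
p^a\Lambda_{m+1}\subset t^{-2}Sb_m+\pi^jL_m .
\]
As $j$ is arbitrary, \ref{tower}.3 at the index $m+1$ gives $|(t^cB_m)^-|\to0$.

Put $H_m=\varphi(B_m)\Psi_m$, so that $b_m=\varphi(b_m)H_m$. The matrices $H_m$ are bounded, and
\begin{equation}\label{almostF}
|(t^cH_m)^-|\to0,\qquad H_mG_m=\theta H_m+q\varphi(G_m)H_m .
\end{equation}
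Moreover, $\det H_m=\Delta_m/(u\varphi(\Delta_m))$ has constant norm and bounded $\ord$.

{\it 2) Passage to the limit.}
Choose a nonprincipal ultrafilter on the integers $m$. Let $K^*$ be the ring of bounded sequences
in $K$ modulo those tending to $0$ along it. This is a complete discretely valued field, on which
$\sigma$ acts isometrically. Extend $\sigma$ to an algebraic closure of $K^*$.

Consider the ring of bounded sequences $(f_m)$ in $\bE$ such that $|(t^cf_m)^-|\to0$ for some $c$.
Taking classes coefficient by coefficient maps it homomorphically to $K^*((t))$, compatibly with
$\theta$ and $\varphi$. We obtain $G\in M_n(K^*[[t]])$ and $H\in t^{-c}M_n(K^*[[t]])$ satisfying the
relation in \eqref{almostF}. The determinant of $H$ is nonzero, of $t$-adic order at most $c$. So
$H$ and $H^{-1}$ have poles of order at most some $c'$ independent of the ultrafilter.

Thus $G$ and $q\varphi(G)$ are the matrices of one connection in bases of two $\theta$-stable
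$K^*[[t]]$-lattices $\mathcal L$ and $\mathcal L'$, with
$t^{c'}\mathcal L'\subset\mathcal L\subset t^{-c'}\mathcal L'$. The space $\mathcal L/t\mathcal L$
is a subquotient of $t^{-c'}\mathcal L'/t^{c'+1}\mathcal L'$. Hence every eigenvalue of $G(0)$ has
the form $q\sigma(\beta)+j$, where $\beta$ is again an eigenvalue of $G(0)$ and $j$ is an integer
in $[-c',c']$.

Iterating this relation, we reach in at most $n$ steps an eigenvalue $\beta$ with
$\beta=q^s\sigma^s(\beta)+J$, where $1\leq s\leq n$ and $J$ is a bounded integer. The right side is
a contraction of $\beta$, so $\beta=J/(1-q^s)$. The eigenvalues of $G(0)$ therefore lie in a finite
set $\Sigma\subset\Q$ depending only on $n$, $q$ and $c'$. Along every ultrafilter, the
characteristic polynomial of $G_m(0)$ thus tends to one of the finitely many monic polynomials of
degree $n$ with roots in $\Sigma$. The proposition follows.
\end{proof}

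\subsection{Overconvergence of horizontal sections}

\begin{theo}\label{local}
Let $N$ be a differential module over $\bE^\dag$ such that $D=\bE\otimes N$ admits a Frobenius
structure. Then every horizontal element of $D$ lies in $N$. Moreover, every Frobenius structure
on $D$ preserves $N$.
\end{theo}

\begin{proof}
The second assertion is the first one for $\Hom(\varphi^*N,N)$. By duality, it suffices to prove
that every horizontal linear form $\ell:D\to\bE$ maps $N$ into $\bE^\dag$.

{\it 0) Reduction to the Robba condition.}
Since $D$ has a Frobenius structure, its generic radius of convergence is $1$. The spectral norm of
$d/dt$ on $N$ at radius $r$ is an infimum of continuous functions of $r$, so it is upper
semicontinuous at $r=1$. Hence $N$ is solvable at $1$.

We now use Kedlaya's monodromy theorem without Frobenius (\cite{Ke15}, \cite[22.1.4]{Ke22}): a
differential module over the Robba ring which is solvable at $1$ satisfies the Robba condition after
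pull-back along some finite separable extension of $k((t))$. Write this extension as $k'((t'))$.
It defines a finite extension $\bE'^\dag$ of $\bE^\dag$ of the same kind, with completion
$\bE'=\bE\otimes_{\bE^\dag}\bE'^\dag$. In particular $\bE\cap\bE'^\dag=\bE^\dag$. The Frobenius
structure extends to $\bE'\otimes D$, and the Taylor isomorphism converts it into one for the lift
$t'\mapsto t'^q$ (see \cite[17.3.1]{Ke22}). We may therefore assume that we are in the situation of
\ref{setting}.

{\it 1) The values of $\ell$ on the bases $b_m$.}
By \ref{projector}, $\ell$ commutes with $\varphi^m\psi^m$. So $\ell_m=\varphi^{-m}\ell\varphi^m$ is
a well-defined horizontal linear form. We have $\ell_m\varphi=\varphi\ell_{m+1}$ and
$\psi\ell_m=\ell_{m+1}\psi$. Scale $\ell$ so that $\ell_{m_0}(L_{m_0})\subset\bO$. Then
$\ell_m(L_m)\subset\bO$ for $m\geq m_0$, by \ref{lattices}.

For fixed $j$ and large $m$, the module $\ell_{m_0}(Sb_{m_0})$ lies in $t^{-q^{m-m_0}}S+\pi^j\bO$.
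Hence $\ell_m(\Lambda_m)\subset t^{-1}S+\pi^j\bO$. By \ref{tower}.3, the row vectors
$v_m=\ell_m(b_m)\in\bO^n$ satisfy
\begin{equation}\label{vm}
|(t^cv_m)^-|\to0,\qquad \theta v_m=v_mG_m,\qquad v_m=\varphi(v_{m+1})\Psi_m .
\end{equation}
Since $\varphi^m(b_m)$ is a basis of $N$, it is enough to show that some $v_m$ has entries in
$\bE^\dag$. From now on we use only \eqref{vm}, \eqref{gauge}, \ref{residues} and \ref{tower}.1, with
$O(\eta^{q^m})$ in place of $\eta^{q^m}$.

{\it 2) Reduction to $\Sigma=\{0\}$.}
These properties and the desired conclusion are preserved by two operations. The first substitutes
$t^s$ for $t$, multiplies $G_m$ and $\Sigma$ by $s$, and replaces $\rho$ by $\rho^{1/s}$. It lets us
assume that $\Sigma\subset\Z$. The second replaces $(v_m,\Psi_m,G_m)$ by
\[
\bigl(v_mP_m,\ \varphi(P_{m+1})^{-1}\Psi_mP_m,\ P_m^{-1}G_mP_m+P_m^{-1}\theta P_m\bigr),
\]
where $P_m\in\mathrm{GL}_n(\V[t,t^{-1}])$ has bounded degree in $t^{\pm1}$. For this operation the
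conditions on $G_m^-$ and $G_m(0)$ have to be checked.

Suppose that $\Sigma$ has at least two elements, and put $z=\min\Sigma$. For large $m$, consider the
sum of the generalised eigenspaces of $G_m(0)$ for the eigenvalues close to $\Sigma\setminus\{z\}$.
It is defined over $K$. Choose $U_m\in\mathrm{GL}_n(\V)$ whose first columns span it, and put
$P_m=U_m\,\mathrm{diag}(1,t)$ in block form. If $G_{ij}$ are the blocks of $U_m^{-1}G_mU_m$, then
$G_{21}(0)=0$, and the new connection matrix is
\[
\begin{pmatrix}G_{11}&tG_{12}\\ t^{-1}G_{21}&G_{22}+1\end{pmatrix}.
\]
Its polar part is still $O(\eta^{q^m})$, and so is the constant term of its upper right block. Thus
$z$ is replaced by $z+1$ in $\Sigma$. After finitely many such steps, $\Sigma=\{z\}$. We then take
$P_m=t^{-z}$.

{\it 3) Removal of the poles.}
Suppose that $|(t^j\Psi_m)^-|=O(\eta^{q^m})$ for some $j\geq1$. Let $X_m$ be the coefficient of
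$t^{-j}$ in $\Psi_m$. By \eqref{gauge},
\[
jX_m+X_mG_m(0)-q\,\sigma(G_{m+1}(0))X_m=O(\eta^{q^m}).
\]
The linear operators applied to $X_m$ here are bounded, and their eigenvalues tend to $j$. So their
inverses are bounded, and $X_m=O(\eta^{q^m})$. Descending induction on $j$ gives
$|\Psi_m^-|=O(\eta^{q^m})$. The same argument applied to $\theta v_m=v_mG_m$ gives $|v_m^-|\to0$.

Since $v_{m+1}$ and $\Psi_m$ are integral, \eqref{vm} implies
$|v_m^-|\leq\max(|v_{m+1}^-|,|\Psi_m^-|)$. Iterating, we obtain
\[
|v_m^-|\leq\sup_{j\geq m}|\Psi_j^-|=O(\eta^{q^m}).
\]

{\it 4) Conclusion.}
Fix a large $m_1$. For $m>m_1$, we have $\varphi^{m_1}(v_{m_1})=\varphi^m(v_m)Q_m$, where
\[
Q_m=\varphi^{m-1}(\Psi_{m-1})\cdots\varphi^{m_1}(\Psi_{m_1}),\qquad |Q_m|\leq1,\qquad
|Q_m|_\rho\leq C^{q^m}.
\]
Split $v_m$ into $v_m-v_m^-\in S^n$ and $v_m^-$. The coefficient of $t^{-i}$ in
$\varphi^{m_1}(v_{m_1})$ then has norm at most $\max(C^{q^m}\rho^i,\,C\eta^{q^m})$. For large $i$,
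take the largest $m$ with $C^{q^m}\leq\rho^{-i/2}$. Then $q^m$ is at least a fixed positive multiple
of $i$, so these coefficients decay exponentially. Hence $v_{m_1}$ has entries in $\bE^\dag$.
\end{proof}

\begin{theo}\label{global}
Let $\X$ be a smooth formal scheme, $T$ a divisor of $X$ and $U=X\setminus T$. Let $E_1$, $E_2$ be
isocrystals on $U$ overconvergent along $T$. Suppose that the underlying convergent isocrystals
$\widehat E_1$, $\widehat E_2$ admit Frobenius structures on a dense open subset of $U$. Then
\[
\Hom(E_1,E_2)=\Hom(\widehat E_1,\widehat E_2).
\]
In particular, every Frobenius structure on $\widehat E_1$ comes from a unique one on $E_1$.
\end{theo}

\begin{proof}
The question is local, so let $\X=\Spf A$ and let $f\in A$ lift a reduced equation of $T$. Put
$A^\dag=\Gamma(\X,\cO_\X(\hdag T)_\Q)$. An element of $A\{1/f\}$ lies in $A^\dag$ if and only if its
pole order along $f$ modulo $\pi^j$ is $O(j)$.

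Let $\xi$ be a generic point of $T$. On a small affine neighbourhood $\Spf A'$ of $\xi$, choose
\'etale coordinates $f,x_2,\dots,x_d$, and the Frobenius lift raising them to the $q$-th power. By
\'etaleness, the $f$-adic completion of $A'$ is $(A'/f)[[t]]$, with $f\mapsto t$ and
$x_i\mapsto x_i$. This identification respects the Frobenius lifts and sends $\partial/\partial f$
to $d/dt$. Let $\V_\xi$ be the completed direct limit of $(A'/f)_\xi$ under Frobenius. It is a
complete discrete valuation ring with uniformiser $\pi$ and perfect residue field, on which Frobenius
is an automorphism. We obtain a map $\iota_\xi:A\{1/f\}\to\bO_\xi$, where $\bO_\xi$ is the ring
$\bO$ built on $\V_\xi$.

The map $A/(\pi^j,f)\to\prod_\xi\V_\xi/\pi^j$ is injective. For $j=1$ this holds because $T$ is
reduced, and the general case follows by flatness. So the pole order of an element modulo $\pi^j$
is the largest pole order of its images under the $\iota_\xi$. Thus $h\in A\{1/f\}_\Q$ lies in
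$A^\dag$ if and only if $\iota_\xi(h)\in\bE_\xi^\dag$ for every $\xi$.

Regard $E=E_1^\vee\otimes E_2$ as a finite projective $A^\dag$-module. Theorem \ref{local} applies
to each $\bE^\dag_\xi\otimes E$. Hence every linear form on $E$ sends a horizontal section of
$\widehat E$ into $A^\dag$, and such a section lies in $E$. For the last assertion, apply this to a
Frobenius structure and to its inverse.
\end{proof}

\section{Stability of holonomicity}

\subsection{Modules with a Frobenius structure away from the divisor}

\begin{vide}[Results used]\label{facts}
Let $\X$ be a smooth formal scheme, $T$ a divisor of $X$ and $\U$ its complement.
\begin{enumerate}
\item[(a)] A coherent $\D^\dag_\X(\hdag T)_\Q$-module which vanishes on $\U$ is zero
\cite[4.3.12]{Be96}. So restriction to $\U$ is exact and faithful, and no component of the support
of such a module lies in $T$.
\item[(b)] Such a module is an isocrystal overconvergent along $T$ if and only if its restriction to
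$\U$ is $\cO_{\U,\Q}$-coherent (Berthelot, see \cite[2.2.12]{Ca06b}). If this isocrystal has a
Frobenius structure, it is an overholonomic $\D^\dag_{\X,\Q}$-module \cite[\S2.3]{CT}.
\item[(c)] For a closed immersion $i$, the functors $i_+$ and $i^!$ identify coherent modules on the
source with coherent modules on the target supported on the source. This also holds with
overconvergent singularities along a divisor inducing a divisor on the source
(Berthelot--Kashiwara, see \cite[5.3.3]{Be02}, \cite[\S3.1]{Ca04}). It preserves the holonomicity
of $F$-modules \cite[1.14]{Ca09}. A holonomic $F$-module is $\cO_\Q$-coherent on a dense open set
\cite[5.3.5]{Be02}.
\item[(d)] Overholonomicity is a local property. It is stable under cones, direct summands,
extraordinary inverse images, the functors $\RG_Z$ and proper direct images. Overholonomic
$F$-modules are holonomic \cite{Ca09}.
\item[(e)] Let $T'\supset T$ be a divisor. A coherent $\D^\dag_\X(\hdag T')_\Q$-module which is
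coherent over $\D^\dag_{\X,\Q}$ is also coherent over $\D^\dag_\X(\hdag T)_\Q$ \cite[\S3.5]{Ca16}.
\item[(f)] The $\D^\dag_\X(\hdag T)_\Q$-linear dual $\DD_T$ is an involution of
$D^{\mathrm b}_{\mathrm{coh}}$ which commutes with $F^*$. The dual of a holonomic $F$-module is a
holonomic $F$-module \cite{Vi00}, \cite{NH}.
\item[(g)] Let $h:\PP\to\X$ be proper and smooth. With overconvergent singularities along $T$ and
$h^{-1}(T)$, the functors $h_+$ and $h^!$ preserve $D^{\mathrm b}_{\mathrm{coh}}$, and $h_+$ is left
adjoint to $h^!$, compatibly with restriction to open subsets of $\X$ (\cite{Vi04},
\cite[\S1.2]{Ca06b}).
\end{enumerate}
\end{vide}

The next lemma is a form of Noether normalisation. The device of adding $p$-th powers is the one
used in \cite{Ke05} and \cite{Ac}.

\begin{lemm}\label{noether}
Suppose that $X$ is affine and connected and that $T=V(f)$. Let $Z\subset X$ be a reduced closed
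subscheme of dimension $d\geq0$, and let $Z^\circ$ be a dense open subset of $Z$ disjoint from $T$.
If $d=0$, suppose that $T$ is empty. Then there are a morphism $g:X\to\A^d_k$ and a divisor $H$ of
$\A^d_k$ such that:
\begin{enumerate}
\item $g|Z$ is finite, and $T'=g^{-1}(H)$ is a divisor containing $T$;
\item $Y=Z\setminus T'$ is contained in $Z^\circ$ and is \'etale over $V=\A^d_k\setminus H$.
\end{enumerate}
In particular, $\dim(Z\cap T')<d$.
\end{lemm}

\begin{proof}
For $d=0$, take $H$ empty. Let $d\geq1$. Choose a finite map $(u_1,\dots,u_d):Z\to\A^d_k$. Choose
functions $w_1,\dots,w_d$ on $Z$ which are \'etale coordinates at some point of each component of
dimension $d$. The $w_i$ are integral over $k[u_1,\dots,u_d]$. So there is $\delta$ such that
$|w_i|\leq\max(1,|u_1|,\dots,|u_d|)^\delta$ for every valuation of $\cO(Z)$ trivial on $k$. Take
$p^s>\max(\delta,1)$ and put $g_i=w_i+u_i^{p^s}$. If all $|g_i|\leq1$, then all $|u_i|\leq1$. Hence
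$(g_1,\dots,g_d)$ is finite. It is generically \'etale on the components of dimension $d$, since
$dg_i=dw_i$.

As $\dim(Z\cap T)<d$, there is a nonzero polynomial $P$ with $P(g_1,\dots,g_d)\in f\cO(Z)$. After
an automorphism of $\A^d_k$, we may take $P$ monic in $x_1$. Multiplying by $x_1$ if necessary, we
may take its degree in $x_1$ prime to $p$. Then $(P,x_2,\dots,x_d)$ is a finite and generically
\'etale endomorphism of $\A^d_k$. Composing with it, we may assume that $g_1\in f\cO(Z)$.

Lift the $g_i$ to $X$, with $g_1\in f\cO(X)$. Take for $H$ a divisor containing $V(x_1)$, the image
of $Z\setminus Z^\circ$ and the image of the locus where $g|Z$ is not \'etale.
\end{proof}

\begin{prop}\label{stratum}
With the notations of \ref{noether}, let $\U'$ be the complement of $T'$ in $\X$. Let $\cC$ be the
category of coherent $\D^\dag_\X(\hdag T')_\Q$-modules whose restriction to $\U'$ is the direct
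image of a convergent isocrystal on $Y$ admitting a Frobenius structure. Then restriction to $\U'$
is fully faithful on $\cC$, and every object of $\cC$ is an overholonomic $\D^\dag_{\X,\Q}$-module.
\end{prop}

\begin{proof}
{\it 0) Reduction to a proper projection.}
Put $\fS=\widehat\A^d_\V$. A closed immersion $\X\hookrightarrow\widehat\A^N_\V$ and a lift of $g$
define an immersion of $\X$ into $\PP=\widehat\bP^N_\V\times\fS$. Let $h:\PP\to\fS$ be the
projection and put $H'=h^{-1}(H)$. The scheme $Z$ is finite over $\A^d_k$, so it is closed in $P$.
By (a) and (c) of \ref{facts}, we may regard the objects of $\cC$ as coherent
$\D^\dag_\PP(\hdag H')_\Q$-modules supported on $Z$. By (d), it suffices to argue on $\PP$. Let
$a:Y\to V$ be the finite \'etale map induced by $h$.

{\it 1) The direct image.}
Let $\G\in\cC$ correspond over $V$ to the convergent isocrystal $G$ on $Y$. By (g), $E=h_+\G$ is a
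coherent complex over $\D^\dag_\fS(\hdag H)_\Q$. Its restriction to $V$ is $a_*G$. By (a) and (b),
$E$ is an isocrystal overconvergent along $H$. Since $a_*G$ admits a Frobenius structure, so does
$E$, by Theorem \ref{global}. Hence $E$ is overholonomic.

{\it 2) The adjunction map.}
Put $R(E)=\RG_Zh^!E$. By (d), this complex is overholonomic. It is unchanged by $(\hdag H')$, so it
is coherent over $\D^\dag_\PP(\hdag H')_\Q$. Over $V$, it is the direct image of the isocrystal
$a^*a_*G$ on $Y$. By (a), it is therefore an object of $\cC$.

We have $\RG_Z\G\cong\G$, because by (a) the localisation of $\G$ along any divisor containing $Z$
is zero. The unit $\G\to h^!h_+\G$ thus induces a functorial map $\epsilon:\G\to R(h_+\G)$. Over $V$,
this is the unit of an adjunction whose left adjoint is the functor $a_*$ on convergent isocrystals.
By uniqueness of adjoints, it is isomorphic there to the map $G\to a^*a_*G$ given by the diagonal
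of $Y\times_VY$. The diagonal is open and closed, so $\epsilon$ is split injective over $V$. By (a),
$\epsilon$ is injective.

{\it 3) Full faithfulness.}
Let $u$ be a morphism between the restrictions over $V$ of $\G_1,\G_2\in\cC$. By Theorem
\ref{global}, $h_+u$ extends to a morphism $w:h_+\G_1\to h_+\G_2$. The composite
\[
\G_1\xrightarrow{\ \epsilon\ }R(h_+\G_1)\xrightarrow{R(w)}R(h_+\G_2)\longrightarrow
R(h_+\G_2)/\epsilon(\G_2)
\]
vanishes over $V$ by functoriality of $\epsilon$. By (a) it vanishes. So $R(w)$ induces an extension
of $u$, which is unique by (a).

{\it 4) Conclusion.}
By step 3), a retraction of $\epsilon$ over $V$ extends to a retraction of $\epsilon$. Thus $\G$ is
a direct summand of the overholonomic module $R(E)$.
\end{proof}

\begin{defi}
Let $\cA(\X,T)$ be the category of coherent $\D^\dag_\X(\hdag T)_\Q$-modules $\E$ such that every
point of $\U$ has a neighbourhood in $\U$ on which $\E$ is holonomic and admits a Frobenius
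structure. Its morphisms are all the $\D^\dag_\X(\hdag T)_\Q$-linear maps. It is stable under $F^*$
and, by (a) and (f) of \ref{facts}, under $\DD_T$.
\end{defi}

\begin{theo}\label{main}
Let $\X$ be a smooth formal $\V$-scheme, $T$ a divisor of $X$ and $\U$ its complement.
\begin{enumerate}
\item Every object of $\cA(\X,T)$ is an overholonomic $\D^\dag_{\X,\Q}$-module. More generally, a
complex of $D^{\mathrm b}_{\mathrm{coh}}(\D^\dag_\X(\hdag T)_\Q)$ with cohomology in $\cA(\X,T)$ is
overholonomic.
\item Restriction to $\U$ is fully faithful on $\cA(\X,T)$. In particular, for $\E\in\cA(\X,T)$,
every Frobenius structure on $\E|\U$ extends uniquely to $\E$.
\end{enumerate}
\end{theo}

\begin{proof}
The assertion on complexes follows from that on modules by (d). Write $\cA=\cA(\X,T)$. Let
$\E,\FF\in\cA$ and let $u:\E|\U\to\FF|\U$ be a morphism. We show that $\E$ is overholonomic and that
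$u$ extends, by induction on the dimension $d$ of the union $Z$ of the two supports. There is nothing
to prove if $Z$ is empty. By (a) and (d), both questions are local. So we may assume that $\X$ is
affine and connected, that $T$ is principal, and that $T$ is empty if $d=0$.

By (a) and (c), there is a smooth dense open subset $Z^\circ$ of $Z$, disjoint from $T$, along which
$\E$, $\FF$ and $\DD_T\E$ are direct images of convergent isocrystals admitting Frobenius structures.
Choose $T'$ by \ref{noether}, and let $\cC$ be as in \ref{stratum}. For $\M\in\cA$, put
$\M'=\M(\hdag T')$, and let $\M_0$ and $\M_1$ be the kernel and the cokernel of $\M\to\M'$.

{\it 1) Overholonomicity.}
Suppose that $\M\in\cA$ is supported on $Z$ and that $\M'\in\cC$. This is the case for $\E$ and
$\FF$. By \ref{stratum}, $\M'$ is overholonomic. By (e), it is coherent over
$\D^\dag_\X(\hdag T)_\Q$. Locally on $\U$, a Frobenius structure on $\M$ induces one on $\M'$, and
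$\M\to\M'$ becomes a morphism of holonomic $F$-modules. Hence $\M_0$ and $\M_1$ belong to $\cA$.
They are supported on $Z\cap T'$, so they are overholonomic by induction. Therefore $\M$ is
overholonomic.

{\it 2) Reduction to a target with smaller support.}
By \ref{stratum}, $u|\U'$ extends to $u':\E'\to\FF'$. By (a) on $\U$, the restriction $u'|\U$ is the
localisation of $u$. Let $\G$ be the kernel of the map $\E\oplus\FF\to\FF'$ given by
$(x,y)\mapsto y-u'(x)$. The map $(x,y)\mapsto(x,y-u(x))$ identifies $\G|\U$ with
$(\E\oplus\FF_0)|\U$, so $\G\in\cA$. Let $w:\G|\U\to\FF_0|\U$ be the second projection. It suffices
to extend $w$ to $\X$. Indeed, the kernel of such an extension projects isomorphically onto $\E$ by
(a), and is then the graph of an extension of $u$.

{\it 3) Extension of $w$.}
By biduality, it suffices to extend the dual map $(\DD_T\FF_0)|\U\to(\DD_T\G)|\U$. Its source is
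supported on $T'$, so it factors through $(\DD_T\G)_0|\U$. On $\U'$, the module $\DD_T\G$ is
isomorphic to $\DD_T\E$. Step 1) thus applies to $\DD_T\G$ and gives $(\DD_T\G)_0\in\cA$. Both
$\DD_T\FF_0$ and $(\DD_T\G)_0$ are supported on $Z\cap T'$, and the induction hypothesis provides
the extension.
\end{proof}

\begin{rema}
For $T$ empty, Theorem \ref{main} says that holonomic $F$-complexes are overholonomic. With (d), it
thus contains the conjectures of \cite[5.3.6]{Be02}. It does not conflict with Berthelot's example
recalled in \cite[2.1.2]{Ca11}, since in that example the restriction to $\U$ has no Frobenius
structure either.
\end{rema}

\begin{coro}\label{generic}
Let $\E$ be an irreducible coherent $\D^\dag_{\X,\Q}$-module. Suppose that on some open subset $\U$
it is nonzero, is holonomic and admits a Frobenius structure. Then $\E$ admits a Frobenius structure
on $\X$, and it is holonomic and overholonomic.
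\end{coro}

\begin{proof}
We may assume that $\X$ is connected and $\U$ is affine. The complement $T$ of $\U$ is then a
divisor. By \ref{main}, $\E(\hdag T)$ is overholonomic, and the Frobenius structure of $\E|\U$
extends to a Frobenius structure $\Phi$ on $\E(\hdag T)$. By irreducibility, $\E$ embeds in
$\E(\hdag T)$. By Frobenius descent \cite{Be00}, $\Phi(F^*\E)$ is also an irreducible coherent
submodule. These two submodules agree on $\U$, so they are equal. Thus $\E$ is an $F$-submodule of a
holonomic $F$-module. It is holonomic, and \ref{main} applies to it with the empty divisor.
\end{proof}

\subsection{A counterexample for extensions}

The hypothesis of Theorem \ref{main} cannot be imposed on the irreducible constituents of $\E|\U$
alone. The construction below is in the spirit of the approximation method of Anosov and Katok.

\begin{theo}\label{counter}
Let $\X=\Spf\V\{t\}$ and $T=V(t)$. There is a coherent $\D^\dag_\X(\hdag T)_\Q$-module $\E$ such that
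$\E|\U$ is an extension of $\cO_{\U,\Q}$ by $\cO_{\U,\Q}$, but $\E$ is not coherent over
$\D^\dag_{\X,\Q}$.
\end{theo}

\begin{proof}
{\it 1) The inductive step.}
Consider data $(G,a,w,z)$, where $G\in M_2(K[t])$ has trace zero, $a\geq1$ is an integer, and the
columns $w,z\in K[t]^2$ satisfy
\[
\det(w,z)=1,\qquad (\theta+G)w=aw,\qquad (\theta+G)z=-az .
\]
We claim that there are new data $(G',a',w',z')$ with $a'>a$ for which $|G'-G|$ and
$|t^{-a'}w'-t^{-a}w|$ are as small as we wish.

Put $y=w+t^{2a}z$, so that $(\theta+G)y=ay$. Choose a small $\varepsilon\in K^\times$. For a power
$n\geq2a$ of $p$, put $a'=a+n$ and $w'=t^nw+\varepsilon y$. Then
\[
t^{-a'}w'-t^{-a}w=\varepsilon t^{-a'}y,\qquad (\theta+G-a')w'=-n\varepsilon y .
\]
The vector $z''=\varepsilon^{-2}t^{n-2a}w+\varepsilon^{-1}z$ satisfies $\det(w',z'')=1$. The norms
of $w'$ and $z''$ are bounded independently of $n$. So there is $J\in M_2(K[t])$ of trace zero, with
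norm bounded independently of $n$, such that $Jw'=\varepsilon y$. Put $G'=G+nJ$, with $n$ large.
Then $(\theta+G')w'=a'w'$. As the trace is zero, $(\theta+G')z''=-a'z''+\sum_{i\geq0} g_it^iw'$ for
some polynomial $\sum g_it^i$. We take $z'=z''-\sum_i(i+2a')^{-1}g_it^iw'$.

{\it 2) The module.}
Start from $G_1=\mathrm{diag}(1,-1)$, $a_1=1$ and the standard basis, and iterate. Put
$v_l=t^{-a_l}w_l$ and $s_l=t^{a_l}z_l$. Both are killed by $\theta+G_l$. We can arrange that
$|v_{l+1}-v_l|\leq|p|^l$, and that $G_l$ converges to a matrix $G\in M_2(\V\{t\}_\Q)$ with
\begin{equation}\label{fast}
|(G-G_l)s_l|\leq|s_l|_{|p|}\quad\text{for all }l .
\end{equation}
Let $\E$ be $\cO_\X(\hdag T)_\Q^2$ with the connection $\theta+G$. On $\U$, the section $v=\lim v_l$
is horizontal and congruent to $(t^{-1},0)$ modulo $p$. The map $\det(v,\cdot)$ is a horizontal
surjection onto $\cO_{\U,\Q}$ with kernel $\cO_{\U,\Q}v$. So $\E|\U$ is an extension of the required
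kind. In particular, its connection is convergent. As in step 0) of \ref{local}, the generic radius
of convergence at radius $r$ tends to $1$ with $r$. Hence the connection is overconvergent, and $\E$
is a coherent $\D^\dag_\X(\hdag T)_\Q$-module \cite[\S4.4]{Be96}.

{\it 3) Failure of coherence.}
We have $\Gamma(\X,\E)=\bigcup_rM_r$, where $M_r$ is the Banach space of pairs of analytic functions
on $r\leq|t|\leq1$. Let $[x,s]$ be the coefficient of $t^{-1}$ in $\det(x,s)$. Since $G$ has trace
zero, $[Px,s]=[x,{}^{\mathrm t}Ps]$ for every $P\in D^\dag=\Gamma(\X,\D^\dag_{\X,\Q})$. Write the
transpose as ${}^{\mathrm t}P=g+Q\partial$, with $g\in\V\{t\}_\Q$, $Q\in D^\dag$ and $\partial=d/dt$.
The operator $Q$ is bounded for $|\cdot|$, and $\partial$ sends the section $s_l$ of $\E$ to
$t^{-1}(G-G_l)s_l$. By \eqref{fast}, for fixed $P$ and fixed $x\in M_r$ with $r\geq|p|$,
\[
|[Px,s_l]|=O(|s_l|_r)\quad\text{as }l\to\infty .
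\]
Suppose that $\E$ is coherent over $\D^\dag_{\X,\Q}$. By Theorem A \cite[3.6.5]{Be96},
$\Gamma(\X,\E)$ is generated over $D^\dag$ by some such $M_r$. Then $|[x,s_l]|=O(|s_l|_r)$ for every
$x\in\Gamma(\X,\E)$. Take $r<r'<1$. By the Banach--Steinhaus theorem, the norm of $[\,\cdot\,,s_l]$
on $M_{r'}$ is $O(|s_l|_r)$. Testing on monomials shows, however, that this norm is at least
\[
r'|s_l|_{r'}\geq r'(r'/r)^{a_l}|s_l|_r .
\]
Since $a_l\to\infty$, this is a contradiction.
\end{proof}

\subsection{Projective direct images without Frobenius structure}

\begin{vide}[Results used]\label{facts2}
Following \cite{Ca-hol}, a coherent $\D^\dag_{\X,\Q}$-module $\M$ is holonomic if $\DD\M$ is
concentrated in degree $0$. For $F$-modules this agrees with Berthelot's definition. By the same
paper, holonomic modules form a Serre subcategory of the coherent modules, stable under $\DD$, and
$\DD$ sends coherent complexes in degrees $\geq0$ to complexes in degrees $\leq0$.

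Proper direct images preserve coherence and commute with $\DD$ \cite{Vi04}. If $u$ is smooth of
relative dimension $e$, the functor $u^*=u^![-e]$ is exact on coherent modules and commutes with
$\DD$ \cite[\S5]{Ab14}. So it preserves holonomicity. If $u$ has a section, then $u^*$ is faithful
and also reflects holonomicity. Finally, we use smooth base change \cite[\S5]{Ab14} and the
projection formula for quasi-coherent complexes \cite[\S2.1]{Ca04}.
\end{vide}

\begin{lemm}\label{line}
Let $h:\PP=\widehat\bP^1_\V\times\fS\to\fS$ be the projection, and let $\M$ be a holonomic
$\D^\dag_{\PP,\Q}$-module. Then $h_+\M$ has holonomic cohomology.
\end{lemm}

\begin{proof}
We may assume that $\fS$ is affine. The complex $h_+\M$ is computed by the relative de Rham complex
and lies in degrees $\geq-1$. The coherent module $\NN=\cH^{-1}h_+\M$ consists of the sections of
$h_*\M$ which are horizontal along the fibres. We first show that the natural map $h^*\NN\to\M$ is
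injective.

This map comes, by flat extension of scalars, from a map $h^*\NN^{(m)}\to\M^{(m)}$ of coherent
$\widehat\D^{(m)}_{\PP,\Q}$-modules \cite[\S\S3.5--3.6]{Be96}. Let $N$ be the Banach module of
sections of $\NN^{(m)}$. On a standard chart with coordinate $x$, the sections of $h^*\NN^{(m)}$ are
the series $s=\sum s_ix^i$ with $s_i\in N$ tending to $0$. The kernel is closed, and
\[
s_i=\sum_{j\geq0}\frac{(-x)^j}{j!\,i!}\,\partial_x^{i+j}s .
\]
So, on this chart, the kernel is the pull-back of a submodule of $N$. The submodules given by the two
charts coincide, as one sees on the overlap. Thus the kernel of $h^*\NN\to\M$ is the pull-back of a
submodule of $\NN$. This submodule is zero, because $\NN\subset h_*\M$.

It follows that $h^*\NN$ is holonomic, and hence so is $\NN$. By the projection formula,
$h_+h^*\NN$ has cohomology $\NN$, $0$, $\NN$ in degrees $-1$, $0$, $1$. So $\M'=\M/h^*\NN$ satisfies
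$\cH^{-1}h_+\M'=0$, and so do its submodules.

Apply the same construction to $\DD\M'$ and dualise. We obtain a submodule $\M''\subset\M'$ such
that $\M'/\M''$ is the pull-back of a holonomic module and $\cH^{-1}h_+\DD\M''=0$. The complexes
$h_+\M''$ and $h_+\DD\M''$ are dual to each other and lie in degrees $\geq0$. So both are
concentrated in degree $0$, and $h_+\M''$ is holonomic. The lemma follows from the long exact
sequences.
\end{proof}

\begin{theo}\label{direct}
Let $f:\X\to\fS$ be a projective morphism of smooth formal $\V$-schemes. Then $f_+$ sends
$D^{\mathrm b}_{\mathrm{hol}}(\D^\dag_{\X,\Q})$ to $D^{\mathrm b}_{\mathrm{hol}}(\D^\dag_{\fS,\Q})$.
\end{theo}

\begin{proof}
Direct image by a closed immersion is exact and commutes with $\DD$. So we may assume that $f$ is the
projection $\widehat\bP^N_\V\times\fS\to\fS$. Let $\M$ be a holonomic module on its source. Put
$\fS'=\widehat{\mathrm{GL}}_{N+1}\times\fS$, and consider the projections
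\[
r:\fS'\to\fS,\qquad r':\widehat\bP^N_\V\times\fS'\to\widehat\bP^N_\V\times\fS,\qquad
f':\widehat\bP^N_\V\times\fS'\to\fS' .
\]
Let $\mu:(\widehat\bP^1_\V)^N\to\widehat\bP^N_\V$ be the quotient by the symmetric group, and define
\[
b:(\widehat\bP^1_\V)^N\times\fS'\to\widehat\bP^N_\V\times\fS',\qquad (x,g,s)\mapsto(g\mu(x),g,s).
\]
The composite $r'b$ is smooth, because the orbit maps of $\mathrm{GL}_{N+1}$ on $\bP^N$ are smooth.
The composite $f'b$ is a succession of $N$ projections as in \ref{line}. Hence
$f'_+b_+b^!r'^!\M$ has holonomic cohomology.

The map $b$ is finite, surjective and generically \'etale. The trace $b_+\cO_\Q\to\cO_\Q$ and its
dual compose to a horizontal endomorphism of $\cO_\Q$. It is invertible over the dense open set where
$b$ is \'etale, and hence everywhere. So $\cO_\Q$ is a direct summand of $b_+\cO_\Q$. By the
projection formula, $r'^!\M$ is a direct summand of $b_+b^!r'^!\M$. Therefore
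$r^!f_+\M\cong f'_+r'^!\M$ has holonomic cohomology. Since $r$ is smooth and has a section, so does
$f_+\M$.
\end{proof}

\end{document}
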